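\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\C{\mathbf{C}}
\newcommand\Qb{\overline{\mathbf{Q}}}
\newcommand\DD{\mathbb{D}}
\newcommand\card{\mathrm{card}}
\newcommand\tc{\tilde c}
\newcommand\tP{\widetilde P}
\newenvironment{proof}{\par\noindent\emph{Proof.} }{\hfill$\square$\par\medskip}

\title{\Large On the algebraic points where the solutions of a linear differential system take linearly dependent values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract.} {\small We count the algebraic points where the values of a solution of an arbitrary linear differential system over $\Qb$, in any number of variables, satisfy a linear relation over $\Qb$. Functional relations aside, the count is polynomial in the degree, in the logarithmic height of the point, and in the \emph{logarithm} of the logarithmic height of the relation.}
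\end{quote}

\begin{quote}
\textbf{Résumé.} {\small Nous comptons les relations linéaires entre les valeurs, aux points algébriques, d'une solution d'un système différentiel linéaire quelconque sur $\Qb$.}
\end{quote}

\noindent\textbf{Version française abrégée}

\medskip

Soit $Y$ une solution d'un système différentiel linéaire intégrable sur $\Qb$, en plusieurs variables. Considérons, dans un polydisque sans singularité, les relations $c\,Y(\alpha)=0$ de degré au plus $D$, avec $h(\alpha)\le N$ et $h(c)\le B$. Nous montrons qu'elles proviennent toutes de relations fonctionnelles le long d'au plus $\gamma(DN\log B)^\kappa$ variétés algébriques, éventuellement réduites à des points (Théorème~\ref{main}). Le paramètre $B$ disparaît pour les $G$-systèmes, et $N$ et $B$ disparaissent pour les systèmes à coefficients polynomiaux. En une variable, on en déduit une borne pour les points algébriques du graphe de toute fonction holonome transcendante (Théorème~\ref{graph}).

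\par\medskip\centerline{\rule{2cm}{0.2mm}}\medskip

\section{Introduction and results}

Which algebraic numbers does a transcendental analytic function $f$ send to algebraic numbers? For arbitrary $f$ it may be all of them, so one sorts these numbers by degree and height. Write $h$ for the absolute logarithmic height. For $f$ analytic on the disc $D(0,R)$ and $0<r<R$, let $\Sigma_{D,N,B}(f,r)$ be the set of $\alpha\in\Qb$ with $|\alpha|\le r$ and
$$f(\alpha)\in\Qb,\qquad [\Q(\alpha,f(\alpha)):\Q]\le D,\qquad h(\alpha)\le N,\qquad h(f(\alpha))\le B.$$
Surroca \cite{Su} proved that $\card\,\Sigma_{D,N,N}<\gamma D^3N^2$ for arbitrarily large $N$, and that no such bound holds for all $N$ and all $f$.

The functions of greatest interest satisfy differential equations. For them one wants a bound for every $N$. One also wants as little restriction as possible on $h(f(\alpha))$, about which nothing is known in advance. Our first result is of this kind.

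\begin{theorem}\label{graph}
Let $f$ be analytic on $D(0,R)$ and transcendental, and suppose that it satisfies a linear differential equation of order $\ell$ with coefficients in $\Qb[z]$. There are constants $\kappa=\kappa(\ell)$ and $\gamma=\gamma(f,r)$ such that, for all $D\ge1$, $N\ge2$ and $B\ge3$,
$$\card\,\Sigma_{D,N,B}(f,r)\le\gamma\,(DN\log B)^{\kappa}.$$
\end{theorem}

Nothing is assumed about the initial conditions, the singularities or the arithmetic of the equation. So the theorem covers Heun functions, and hypergeometric functions with irrational algebraic parameters, which in general are neither $E$- nor $G$-functions. The earlier bounds for such graphs \cite{Bi19,CY} are polynomial in $B$.

For instance, given $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. For all but $O(H^\varepsilon)$ of the fractions $\alpha\in[-r,r]$ with denominator at most $H$, the number $f(\alpha)$ is either irrational or a fraction with a term larger than $\exp\exp H^{\varepsilon'}$. The weak dependence on $B$ also makes fast growing functions accessible.

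\begin{corollary}\label{integers}
Let $f$ be a transcendental solution, on a half-line $[x_0,\infty)$, of a linear differential equation with coefficients in $\Qb[z]$, and let $A>0$. The number of positive integers $m\in[x_0,H]$ such that $f(m)$ is rational, with denominator at most $\exp(m^A)$, is $O((\log H)^\kappa)$.
\end{corollary}

The function $2^z$ shows that the coefficients must be algebraic. The function $\log z/\log 2$ shows that there can be about $\log H$ such integers.

We now pass to several variables. Let $K\subset\C$ be a number field with ring of integers $\mathcal O_K$, let $z=(z_1,\dots,z_d)$, and consider an integrable system
\begin{equation}\label{sys}
\Delta\,\partial_iY=A_iY\quad(1\le i\le d),\qquad 0\ne\Delta\in\mathcal O_K[z],\quad A_i\in M_n(\mathcal O_K[z]).
\end{equation}
Define matrices $G_\nu\in M_n(K[z])$ by requiring $\Delta^{|\nu|}\partial^\nu Y/\nu!=G_\nu Y$ for all solutions. Let $q_T$ be the least common denominator of the coefficients of the $G_\nu$ with $|\nu|\le T$. It divides $T!$. We call (\ref{sys}) a \emph{$G$-system} if $\log q_T=O(T)$. Gauss--Manin systems are examples \cite{An,AB,DV}.

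Fix a solution $Y$. A \emph{relation} is a pair $(\alpha,c)$, where $\alpha\in\Qb^d$ and $c\in\Qb^n$ is a row vector with some coordinate equal to $1$, such that
$$c\,Y(\alpha)=0.$$
Its \emph{degree} is $[K(\alpha,c):\Q]$. We write $h(\alpha)$ and $h(c)$ for the heights of the projective points $(1:\alpha)$ and $c$.

A \emph{branch} is a connected complex manifold $b\subset\C^d$ which is open in an algebraic set defined over $\Q$ and of pure dimension $\dim b$. Its degree is the least degree of such a set. An algebraic point is a branch of dimension $0$. A meromorphic function on $b$ is \emph{algebraic} if it is algebraic over the field generated over $\Q$ by the coordinate functions on $b$.

The relation $(\alpha,c)$ \emph{lifts to $b$} if $\alpha\in b$ and there is a vector $c(z)$ of holomorphic algebraic functions, on a neighbourhood of $\alpha$ in $b$, with
$$c(\alpha)=c,\qquad c(z)Y(z)=0 .$$
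For example, $Y=(1,\log z_1,\log z_2)^t$ has functional relations along the curves $z_1^p=z_2^q$.

Let $\DD$ be an open polydisc with centre $z_0$ and all radii equal to $\rho$, and let $\|\cdot\|$ be the maximum norm. We impose the condition
\begin{equation}\label{disc}
\rho\ge e^{-N},\quad\text{and}\quad \|z\|\le e^N,\ \ |\Delta(z)|\ge e^{-N}\quad\text{whenever }\|z-z_0\|\le4\rho .
\end{equation}
For a fixed small polydisc around a non-singular point, it holds for all large $N$. Here is our main result.

\begin{theorem}\label{main}
There are constants $\kappa$, depending only on $d$ and $n$, and $\gamma$, depending only on the system \textup{(\ref{sys})}, with the following property. Let $D\ge1$, $N\ge2$, $B\ge3$, and let $Y$ be any solution on $\DD$. Consider the relations of degree at most $D$ with $\alpha\in\DD$, in one of three settings.
\begin{itemize}
\item[\textup{(a)}] The system is arbitrary, $\DD$ satisfies \textup{(\ref{disc})}, $h(\alpha)\le N$ and $h(c)\le B$. Put $X=DN\log B$.
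\item[\textup{(b)}] The system is a $G$-system, $\DD$ satisfies \textup{(\ref{disc})}, $h(\alpha)\le N$, and $h(c)$ is unrestricted. Put $X=DN$.
\item[\textup{(c)}] $\Delta=1$, $\DD=\C^d$, and both heights are unrestricted. Put $X=D$.
\end{itemize}
Then there is a family of at most $\gamma X^\kappa$ branches in $\DD$, each of degree at most $\gamma X^\kappa$, such that each of these relations lifts to a member of the family.
\end{theorem}

In particular, at most $\gamma X^\kappa$ points carry such a relation which lifts to no branch of positive dimension. If the components of $Y$ are linearly independent over the algebraic functions, all the points $\alpha$ lie on one hypersurface of degree polynomial in $X$. Polynomial relations of bounded degree are covered too: apply the theorem to the vector of monomials in the components of $Y$. This operation preserves each of the three types of system.

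Part (a) is a statement of the type of Wilkie's conjecture \cite{PW} for the hypersurface $cY(z)=0$, with $\log B$ in place of $B$. That conjecture is proved for Pfaffian structures in \cite{BNZ}. For leaves of foliations, Binyamini \cite{Bi22} obtains bounds which are polynomial in all logarithmic heights and which involve the algebraic parts of nearby leaves.

The classical results on values of $G$-functions \cite{Bo81,An} concern points very close to the origin, or global relations. Building on these, Baldi, Binyamini and Urbanik \cite{BBU} recently proved that the fibres of a family with no unexpected period relation of bounded degree are dense. They also obtained density one among the integer parameters of a pencil; see also \cite{DZ}. Part (b) confines all the exceptions of height at most $N$, in any dimension, to polynomially many varieties.

Part (c) is a counterpart, for a single relation, of Bombieri's theorem \cite{Bo70}, which needs all the values to be algebraic. For $d=1$, results of this kind come from Siegel's method (compare \cite{BB,Ga}), and we claim no novelty there. The notion of lifting is modelled on Beukers' theorem \cite{Be}.

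We prove no transcendence statement, since every bound depends on $D$. We cannot remove $B$ from (a), and we have not optimized $\kappa$.

The idea of the proof is to read a relation as an initial condition for the dual system. The resulting solution has algebraic Taylor coefficients and stays inside the hypersurface $cY(z)=0$. A polynomial which is small on this hypersurface must then vanish to a high order $T$ along that solution. The height of $c$ is paid once rather than $T$ times, so $T$ can be about $B$, and only $T^{-1}\log q_T\le\log T$ survives.

The tools are classical. Auxiliary functions that are merely small are due to Waldschmidt \cite{Wa81}, and were brought into point counting by Wilkie and Habegger (see \cite{Bi22}). The use of derivatives is Gel'fond's, the Wronskian argument is that of Shidlovskii's lemma \cite{Sh}, and the descent on the dimension follows \cite{PW}.

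\section{Proof of Theorem \ref{graph}}

In this section we assume Theorem \ref{main}. Lemma \ref{lift} does not depend on it, and will be used in its proof.

Let $\Phi$ be the fundamental matrix of (\ref{sys}) on $\DD$ with $\Phi(z_0)=I$. Write $Y=\Phi y$ with $y$ constant, and let $\mathcal H$ be the space of row vectors annihilating $y$. For a relation $(\alpha,c)$ we put
$$\tc=c\,\Phi(\alpha)\in\mathcal H.$$

We use the following standard fact on Wronskians.
\begin{itemize}
\item[(W)] If $\psi_1,\dots,\psi_r$ are linearly independent holomorphic functions on a connected manifold, then in any local coordinates there are multi-indices with $|\nu_j|<r$ such that $\det(\partial^{\nu_j}\psi_l)\not\equiv0$.
\end{itemize}
Indeed, the generic rank of the derivatives of $(\psi_l)$ increases strictly with the order until it stabilizes, and their span is then constant.

Let $b\subset\DD$ be a branch. Call a subspace $E$ of row vectors \emph{algebraic along $b$} if the ratios of the Plücker coordinates of $E\Phi(z)^{-1}$ are algebraic functions on $b$. A sum of such subspaces is again one. Let $E(b)$ be the largest of those contained in $\mathcal H$.

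\begin{lemma}\label{lift}
A relation $(\alpha,c)$ with $\alpha\in b$ lifts to $b$ if and only if $\tc\in E(b)$.
\end{lemma}

\begin{proof}
Suppose that $\tc\in E(b)$, and put $E_z=E(b)\Phi(z)^{-1}$. Choose a set of coordinates onto which $E_\alpha$ projects isomorphically. For $z\in b$ near $\alpha$, let $c(z)$ be the element of $E_z$ which agrees with $c$ in these coordinates. This is a lift.

Conversely, let $c(z)$ be a lift, and let $E\subset\mathcal H$ be the span of the vectors $c(z)\Phi(z)$ for $z$ near $\alpha$. By (W), at a general point $z$ the space $E\Phi(z)^{-1}$ is spanned by finitely many vectors $\partial^\nu(c\,\Phi)\Phi^{-1}$, the derivatives being taken along $b$. By (\ref{sys}) their entries are algebraic. So $E$ is algebraic along $b$, by the identity theorem, and $\tc\in E\subset E(b)$.
\end{proof}

Now let $d=1$ and $Y=(1,f,f',\dots,f^{(\ell-1)})^t$, which solves a system (\ref{sys}) with $n=\ell+1$. If $\alpha$ and $f(\alpha)$ are algebraic, then $c_\alpha=(-f(\alpha),1,0,\dots,0)$ gives a relation, and $h(c_\alpha)=h(f(\alpha))$.

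\begin{lemma}\label{jump}
Let $f$ be transcendental and analytic on a connected open set $\Omega$ where $\Delta\neq0$. Only finitely many relations $(\alpha,c_\alpha)$ with $\alpha\in\Omega$ lift to a branch of dimension $1$.
\end{lemma}

\begin{proof}
By the identity theorem, the families $E(\DD)\Phi(z)^{-1}$ attached to the discs $\DD\subset\Omega$ glue to a family $(E_z)_{z\in\Omega}$. Its Plücker coordinates $\pi_I$ have algebraic ratios. We may assume that $E_z\neq0$. Let $\Pi$ be the plane of the first two coordinates. By Lemma \ref{lift}, it suffices to show that $E_\alpha\cap\Pi\ne0$ for only finitely many $\alpha$.

If $E_z\cap\Pi\ne0$, this intersection is the line spanned by $(-f(z),1,0,\dots,0)$. Were this true for all $z$, the function $f$ would be algebraic. Hence some $\pi_I$ with $I\subset\{3,\dots,n\}$ is not identically zero. A point $\alpha$ with $E_\alpha\cap\Pi\ne0$ is a zero of $\pi_I$, hence of one of the non-zero algebraic functions $\pi_I/\pi_{I'}$. Each of these has finitely many zeros.
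\end{proof}

We prove Theorem \ref{graph}, with constants $\gamma$ depending on $f$ and $r$. By Liouville's inequality, a point of $\Sigma_{D,N,B}$ which is not a zero of $\Delta$ is at distance at least $e^{-\gamma DN}$ from all these zeros. The part of $\{|z|\le r\}$ at such a distance is covered by $\gamma DN$ discs contained in $D(0,R)$ which satisfy (\ref{disc}) with $\gamma DN$ in place of $N$. (Near a zero of $\Delta$, use a bounded number of discs for each dyadic annulus.) Apply Theorem \ref{main}(a) to each disc, and Lemma \ref{jump} to $\Omega=D(0,R)\setminus\{\Delta=0\}$. All but a fixed finite number of the points are then among the branches of dimension $0$, and the bound follows.

For Corollary \ref{integers}, continue $f$ to a right half-plane $\Omega$ free of zeros of $\Delta$. Gronwall's lemma gives $|f(m)|\le\exp(m^\gamma)$ for large $m$, so we may take $B=2H^{\gamma+A}$. Up to a bounded initial segment, $[x_0,H]$ is covered by $O(\log H)$ discs $D(x,x/8)$ satisfying (\ref{disc}) with $N=O(\log H)$. We conclude in the same way.

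\section{Proof of Theorem \ref{main}}

The constants $\gamma$ and $\kappa$ may increase from line to line, and keep the dependence stated in the theorem. The relations considered in the theorem are called \emph{admissible}. Besides Bézout's inequality, we use three known results.

\begin{itemize}
\item[(H)] On a reduced projective algebraic set of pure dimension $w$ and degree $m$, the restrictions of the forms of degree $k$ span a space of dimension at least $\binom{k+w}{w}$ and at most $m\binom{k+w}{w}$ (Chardin \cite{Ch} for the upper bound). The same holds for polynomials of degree at most $k$ on an affine set.
\item[(S)] If a non-zero polynomial of degree $L$ vanishes to order at least $t$ at each point of a finite subset of $\C^s$, then a non-zero polynomial of degree at most $sL/t$ vanishes on this subset (Waldschmidt \cite{Wa77}, Skoda \cite{Sk}).
\item[(M)] A semialgebraic set defined by a bounded number of polynomials of degree at most $\delta$, in a bounded number of real variables, has at most a polynomial in $\delta$ many connected components \cite[Ch.~7]{BPR}.
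\end{itemize}

\subsection{Construction of the branches}

A \emph{cell} of dimension $s$ is a set which, after a permutation of the coordinates, has the form
$$S=\{z\in\C^d:\ g_i(z)=0,\ \partial_ig_i(z)\ne0\ \ (s<i\le d)\},\qquad g_i\in\Z[z_1,\dots,z_i].$$
Let $\delta\ge1$ bound the degrees of the $g_i$, and let $e^\eta$, with $\eta\geq1$, bound the absolute values of their coefficients. Put $J=\prod_{i>s}\partial_ig_i$. Then $S$ is a manifold on which $x=(z_1,\dots,z_s)$ are local coordinates everywhere. Its Zariski closure $\overline S$ is defined over $\Q$, has pure dimension $s$ and has degree at most $\delta^d$. The connected components of $S\cap\DD$ are branches, and by (M) there are at most $\gamma\delta^\kappa$ of them.

\begin{proposition}\label{key}
Let $s\ge1$ and let $b$ be a connected component of $S\cap\DD$. There is a non-zero $g\in\Z[x]$, of degree at most $\gamma(\delta\eta X)^\kappa$, which vanishes at $\alpha$ for every admissible relation $(\alpha,c)$ with $\alpha\in b$ that does not lift to $b$. In case \textup{(c)} the factor $\eta$ may be omitted.
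\end{proposition}

Let us deduce the theorem. Let $\delta'$ be this bound on the degree, and put $M_0=\binom{\delta'+s}{s}$. In cases (a) and (b) we can also control the coefficients of $g$. They solve the linear system expressing that $g$ vanishes at the points $\alpha$ and their conjugates. This system is Galois-stable and its rows have height at most $\delta'N$. Choose a maximal non-zero minor, and set one of the free unknowns equal to $1$ and the others to $0$. The resulting solution is unique, hence rational. By Cramer's rule its height is at most $M_0(\delta'N+\log M_0)$.

Suppose that $g$ vanishes to the exact order $\mu\ge1$ at $x(\alpha)$. Then there are $\nu$ with $|\nu|=\mu-1$, and $i\le s$, such that $g_s=\partial^\nu g/\nu!$ vanishes at $\alpha$ and $\partial_ig_s$ does not. After exchanging $z_i$ and $z_s$, the polynomials $g_s,\dots,g_d$ define a cell of dimension $s-1$ containing $\alpha$. At most $s(\delta'+1)^s$ cells arise in this way.

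So every admissible relation with $\alpha\in S$ either lifts to a component of $S\cap\DD$, or has $\alpha$ in one of a list of cells of dimension $s-1$. In cases (a) and (b), the number of these cells and their parameters $\delta$ and $\eta$ are at most $\gamma(\delta\eta X)^\kappa$. In case (c), their number and their parameter $\delta$ are at most $\gamma(\delta X)^\kappa$. Start from the cell $\C^d$ and iterate $d$ times. Every relation lifts to the branch $\{\alpha\}$, so the process ends in dimension $0$. This proves Theorem \ref{main}.

It remains to prove the proposition. The polynomials of bounded degree form a finite-dimensional space, so it is enough to treat a \emph{finite} set $\mathcal R$ of relations as in the proposition, with a degree bound independent of $\mathcal R$.

\subsection{Local parametrization}

Let $(\alpha,c)\in\mathcal R$ and $F=K(\alpha,c)$. For a place $v$ of $F$, let $|\cdot|_v$ extend the usual absolute value on $\Q$. Put $\varepsilon_v=1$ if $v$ is archimedean and $\varepsilon_v=0$ otherwise, and let
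$$\lambda_v=\varepsilon_v+\log\max(1,\|\alpha\|_v).$$
For a series $\sum a_\mu t^\mu$ in $t=(t_1,\dots,t_s)$, its \emph{$v$-norm at radius $\tau$} is $\sum|a_\mu|_v\tau^{|\mu|}$ if $v$ is archimedean, and $\sup|a_\mu|_v\tau^{|\mu|}$ otherwise. These norms are submultiplicative.

\begin{lemma}\label{param}
There is a number $\Xi$, depending only on $S$ and the system, with $1\le\Xi\le\gamma\delta^2\eta$ and the following property. There is $\omega\in F[[t]]^d$, without constant term, such that $z(t)=\alpha+\Delta(\alpha)\omega(t)$ is a local parametrization of $S$ at $\alpha$. For every $v$, the components of $\omega$, those of $z-\alpha$, and the series
$$\beta=\Delta(z(t))/\Delta(\alpha)-1$$
have $v$-norm at most $2^{-\varepsilon_v}$ at the radius $\tau_v=e^{-\Xi\lambda_v}$.
\end{lemma}

\begin{proof}
Put $j=J(\alpha)$ and $j_0=\Delta(\alpha)$. Write the equations of $S$ at the point $\alpha+(\xi,\zeta)$, with $\xi\in\C^s$, as
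$$\mathsf J\zeta+g^{(1)}(\xi)+g^{(2)}(\xi,\zeta)=0.$$
Here $\det\mathsf J=j$, the map $g^{(1)}$ is linear, and $g^{(2)}$ has order at least $2$. Substitute $\xi=j^2j_0t$ and $\zeta=jj_0u$. The equations become
$$u=\mathcal G(t,u):=-\mathrm{adj}(\mathsf J)\Big(g^{(1)}(t)+\frac{g^{(2)}(j^2j_0t,\,jj_0u)}{j^2j_0}\Big).$$
The division is exact, so the coefficients of $\mathcal G$ are values at $\alpha$ of polynomials over $\mathcal O_K$, of degree at most $\gamma\delta^2$. The $v$-norm of $\mathcal G$ at radius $1$ is at most $e^{\Xi_0\lambda_v}$, with $\Xi_0\le\gamma\delta^2\eta$.

Every monomial of $\mathcal G$ involves $t$ or has degree at least $2$ in $u$. Let $\tau\le e^{-\Xi_0\lambda_v}$. If a series $u(t)$ has norm at most $\tau$ at radius $\tau^2$, then $\mathcal G(t,u(t))$ has norm at most $e^{\Xi_0\lambda_v}\tau^2\le\tau$. The iterates starting from $u=0$ converge $t$-adically to the solution, which therefore satisfies the same bound.

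Take $\omega=(j^2t,\,ju)$. We have $|j|_v\le e^{\gamma\delta\eta\lambda_v}$, $|j_0|_v\le e^{\gamma\lambda_v}$ and
$$\beta=\sum_{|\nu|\ge1}\frac{\partial^\nu\Delta(\alpha)}{\nu!}\,j_0^{|\nu|-1}\omega^\nu .$$
So it suffices to take $\tau=e^{-\Xi\lambda_v/2}$, with $\Xi$ a large enough multiple of $\delta^2\eta$.
\end{proof}

\subsection{Choice of the parameters}\label{choice}

In \S\S\ref{choice}--\ref{zero} we fix an irreducible cone $W$ of row vectors, not contained in $\mathcal H$, of projective dimension $w\ge1$ and degree $m$. We consider only the relations of $\mathcal R$ with $\tc\in W$.

If $B$ or $N$ is not prescribed, we choose it so as to bound the heights in $\mathcal R$. In case (c) we take $z_0=0$, and choose $\rho\ge1$ with $\|\alpha\|<\rho$ throughout $\mathcal R$. Given $Q\ge2$, let $a\ge1$ and $\varphi\ge1$ be such that
$$\|z\|\le e^a,\qquad\|c\,\Phi(z)^{\pm1}\|\le e^\varphi\|c\|\qquad\text{for all $c$ and all }\|z-z_0\|\le2Q\rho .$$
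Put $\sigma=T^{-1}\log q_T$, so that $\sigma\le\log T$.

We need positive integers $k,T,\Lambda,V$ and $L=\Lambda T$, and a real number $U$, such that
\begin{gather}
U\ge\max\{L(N+a),\ L\log Q,\ k(B+\varphi),\ kT(N+\sigma),\ T\Xi N\},\label{budget}\\
V=\Big\lceil\frac{\gamma_1DU}{\log Q}\Big\rceil,\qquad k\ge16n\gamma_1D\delta^dm\Big(\frac VL\Big)^d,\qquad T\ge2(k+1)^n.\label{count}
\end{gather}
The constant $\gamma_1\ge1$ depends only on the system, and is fixed in \S\ref{vanish}. Note that $V\ge L$ and $V\log Q\le2\gamma_1DU$.

\smallskip
\emph{Cases \textup{(a)} and \textup{(b)}.} Take $Q=2$. By (\ref{disc}) and Gronwall's lemma we may take $a=N$ and $\varphi=e^{\gamma N}$. Put $U=2NL$. Then $V/L\le\gamma DN$, whatever the other parameters are. So we can choose successively
$$k=\lceil\gamma\delta^dm(DN)^{d+1}\rceil,\qquad T=\lceil B+\varphi\rceil+2(k+1)^n,\qquad\Lambda=\lceil k(1+\sigma)+\Xi\rceil .$$
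In case (a) we have $\sigma\le\gamma(\log B+N+\log k)$. In case (b) we have $\sigma\le\gamma$.

\smallskip
\emph{Case \textup{(c)}.} By Gronwall's lemma we may take $\varphi=\gamma(1+Q\rho)^{\gamma_2}$, with $\gamma_2\ge1$ depending only on the system. Put
$$Q=T^{1/(2\gamma_2)},\qquad U=2L\log T.$$
Then $V/L\le\gamma D$, and we take $\Lambda=k=\lceil\gamma\delta^dmD^{d+1}\rceil$. As $T\to\infty$ with everything else fixed, we have $a\le\log T$ and $\varphi=O(\sqrt T)$. So all the conditions hold for $T$ large enough.

\smallskip
In every case
\begin{equation}\label{small}
k,\ \Lambda\le\gamma(\delta\eta mX)^\kappa,\quad\text{with $\eta$ omitted in case (c).}
\end{equation}

\subsection{The auxiliary function}

For a polynomial $P(z,c)$, homogeneous of degree $k$ in $c$, put
$$\tP(z,\tc)=P\big(z,\tc\,\Phi(z)^{-1}\big).$$
Fix $z_1\in b$. By (H) there are $\binom{k+w}w$ monomials $c^\mu$ of degree $k$ which are linearly independent on $W\Phi(z_1)^{-1}$. They remain independent on $W\Phi(z)^{-1}$ for $z$ near $z_1$. We look for $P$ among the integer combinations of the
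$$M=\binom{L+s}s\binom{k+w}w$$
monomials $x^\nu c^\mu$ with $|\nu|\le L$. Since $x$ is a system of local coordinates on $b$, a non-zero combination satisfies
\begin{equation}\label{nonzero}
\tP\not\equiv0\quad\text{on }b\times W.
\end{equation}

Suppose that the coefficients of $P$ are at most $e^U$ in absolute value. For $\|z-z_0\|\le2Q\rho$ and $\|\tc\|\le1$ we have
$$|\tP|\le\Gamma:=Me^{U+La+k\varphi}.$$
Moreover $\log M\le\gamma(L+k)$, so $\log\Gamma\le\gamma U$ by (\ref{budget}). Consider the set
$$\mathcal K=\{z\in\overline S:\|z-z_0\|\le2\rho\}\times\{\tc\in W\cap\mathcal H:\|\tc\|\le1\}.$$
Truncate the expansion of $\tP$ in $z-z_0$ at total degree $V$. By Cauchy's inequalities on lines through $z_0$, the error on $\mathcal K$ is at most $\Gamma Q^{-V}$. The truncation is therefore bounded there by $2\Gamma$.

The cone $W\cap\mathcal H$ has pure projective dimension $w-1$ and degree at most $m$. By (H), the truncations, as functions on $\mathcal K$, lie in a complex vector space of dimension at most
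$$M'=\delta^d\binom{V+s}s\cdot m\binom{k+w-1}{w-1}.$$
By (\ref{count}),
$$\frac M{M'}\ge\Big(\frac LV\Big)^s\frac{k}{n\delta^dm}\ge16\gamma_1D,\qquad\text{so}\qquad UM\ge8M'V\log Q .$$

Give this space the supremum norm on $\mathcal K$. By comparing volumes, its ball of radius $2\Gamma$ contains at most $(1+4Q^V)^{2M'}\le Q^{8M'V}$ points at mutual distances greater than $\Gamma Q^{-V}$. On the other hand, more than $e^{UM}$ combinations have their coefficients in $[0,e^U]$. Two of them must have truncations within $\Gamma Q^{-V}$ of each other. Their difference is a non-zero $P$, with integer coefficients at most $e^U$ in absolute value, such that
\begin{equation}\label{tiny}
|\tP|\le2\Gamma Q^{-V}\quad\text{on }\mathcal K .
\end{equation}

\subsection{Vanishing along the relations}\label{vanish}

\begin{lemma}\label{order}
If $(\alpha,c)\in\mathcal R$ and $\tc\in W$, then the function $z\mapsto\tP(z,\tc)$ on $b$ vanishes at $\alpha$ to order at least $T$.
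\end{lemma}

\begin{proof}
Let $\theta$ be a Taylor coefficient of order less than $T$ of $\tP(z(t),\tc)$. We show that $\theta=0$.

\emph{Upper bound.} Let $v_0$ be the place given by $F\subset\C$. Then $\lambda_{v_0}\le1+DN$ and $\|\tc\|\le e^{DB+\varphi}$. For $\|t\|\le\tau_{v_0}\min(1,\rho)$, the point $z(t)$ lies on $\overline S$ and within $\rho$ of $\alpha$, by Lemma \ref{param}. Also $\tc\in W\cap\mathcal H$. So (\ref{tiny}), homogeneity in $\tc$ and Cauchy's inequalities give
$$\log|\theta|\le\log2\Gamma-V\log Q+k(DB+\varphi)+T\big(\Xi(1+DN)+N\big).$$
By (\ref{budget}) this is at most $\gamma DU-V\log Q$.

\emph{Lower bound.} Expanding $\Phi(\alpha)$ by Taylor's formula at $z$ gives
$$\Phi(\alpha)\Phi(z)^{-1}=\sum_\nu G_\nu(z)\Delta(z)^{-|\nu|}(\alpha-z)^\nu.$$
Hence, modulo terms of order greater than $T$ in $t$,
\begin{equation}\label{transport}
\tc\,\Phi(z(t))^{-1}\equiv c\sum_{|\nu|\le T}G_\nu(z(t))\Big(\frac{-\omega}{1+\beta}\Big)^{\nu}.
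\end{equation}
In particular $\theta\in F$.

The matrices $G'_\nu=\nu!\,G_\nu$ satisfy
$$G'_{\nu+e_i}=\Delta\,\partial_iG'_\nu-|\nu|(\partial_i\Delta)G'_\nu+G'_\nu A_i.$$
It follows that $G_\nu$ has degree at most $\gamma|\nu|$, and that at each archimedean place the absolute values of its coefficients sum to at most $\gamma^{|\nu|+1}$.

At radius $\tau_v$, Lemma \ref{param} shows that the components of $z(t)$ have $v$-norm at most $e^{\lambda_v}$, and those of $\omega/(1+\beta)$ at most $1$. So the right side of (\ref{transport}) has $v$-norm at most $\|c\|_v\,e^{\gamma T\lambda_v}|q_T|_v^{\varepsilon_v-1}$. Therefore $\log|\theta|_v\le b_v$, where
$$b_v=\varepsilon_v(U+\log M)+(L+\gamma kT+T\Xi)\lambda_v+k\log\big(\|c\|_v\,|q_T|_v^{\varepsilon_v-1}\big)\ \ge0 .$$
With the weights $n_v=[F_v:\Q_v]/[F:\Q]$, condition (\ref{budget}) gives
$$\sum_vn_vb_v\le U+\log M+(L+\gamma kT+T\Xi)(N+1)+k(B+T\sigma)\le\gamma U .$$
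Since $n_{v_0}\ge1/D$, the product formula shows that either $\theta=0$ or $\log|\theta|\ge-\gamma DU$.

The constants in these two bounds come from (\ref{budget}) alone and do not involve $\gamma_1$. Fix $\gamma_1$ greater than their sum. As $V\log Q\ge\gamma_1DU$, we conclude that $\theta=0$.
\end{proof}

\subsection{The zero estimate}\label{zero}

Let $\mathcal M$ be the span of the forms $\tP(z,\cdot)$ for $z\in b$, and let $Z$ be its cone of common zeros. Choose a basis $p_1,\dots,p_r$ of $\mathcal M$. We have $1\le r\le(k+1)^n\le T/2$ and
$$\tP(z,\tc)=\sum_l\psi_l(z)\,p_l(\tc)\qquad(z\in b),$$
where the $\psi_l$ are holomorphic and linearly independent on $b$.

Say that a cone $W'$ is \emph{rational along $b$} if, for every $z$ in some dense open subset of $b$, the cone $W'\Phi(z)^{-1}$ is defined over the algebraic closure of the field $\Q(z)\subset\C$.

\begin{lemma}\label{wronsk}
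The cone $Z$ is rational along $b$ and does not contain $W$. There is a non-zero $g_0\in\Z[x]$, of degree at most $\gamma\delta^{d+1}r\Lambda$, which vanishes at $\alpha$ for every $(\alpha,c)\in\mathcal R$ with $\tc\in W\setminus Z$.
\end{lemma}

\begin{proof}
That $W\not\subset Z$ is (\ref{nonzero}).

By Cramer's rule, differentiation along $S$ with respect to $x_i$ is given by a vector field with coefficients in $J^{-1}\Z[z]$. Extend it to the variables $c$ by the dual system $\partial_jc=-cA_j/\Delta$. This gives a derivation $\nabla_i$ of $K[z,c,(J\Delta)^{-1}]$ such that $(\nabla_iP)^{\sim}=\partial\tP/\partial x_i$ on $b$, and likewise for any element in place of $P$. The derivation $J\Delta\nabla_i$ has polynomial coefficients of degree at most $\gamma\delta$.

By (W), choose $\nu_1,\dots,\nu_r$ with $|\nu_j|<r$ such that the matrix with entries
$$\psi_{jl}=(J\Delta)^{2|\nu_j|}\,\partial^{\nu_j}\psi_l$$
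has determinant not identically zero on $b$. Put $P_j=(J\Delta)^{2|\nu_j|}\nabla^{\nu_j}P\in K[z,c]$. Its degree in $z$ is at most $L+\gamma\delta r$, and
$$\tP_j=\sum_l\psi_{jl}\,p_l\qquad\text{on }b .$$
Wherever $\det(\psi_{jl})\ne0$, the cone $Z\Phi(z)^{-1}$ is the zero set of the forms $P_j(z,\cdot)$. So $Z$ is rational along $b$.

At the same points the forms $P_j(z,\cdot)$ are linearly independent. Hence some $r\times r$ minor $\Theta\in K[z]$ of their matrix of coefficients is not identically zero on $b$. Its degree is at most $\gamma\delta rL$. On $b$ it equals $\det(\psi_{jl})$ times a holomorphic function, namely the corresponding minor for the forms $p_l(c\,\Phi(z))$.

Let $(\alpha,c)\in\mathcal R$ with $\tc\in W\setminus Z$. The constant vector $(p_l(\tc))_l$ is non-zero. By Lemma \ref{order}, each sum $\sum_l\psi_{jl}\,p_l(\tc)$ vanishes at $\alpha$ to order at least $T-r\ge T/2$. By Cramer's rule so does $\det(\psi_{jl})$, and hence so does $\Theta|_b$.

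Let $S_1$ be the $K$-irreducible component of $\overline S$ containing $b$. The closure of its image under $z\mapsto(x,\Theta(z))$ is a hypersurface $\Psi(x,u)=0$ of $\C^{s+1}$, with $\Psi$ irreducible in $K[x,u]$. A general line of $\C^{s+1}$ is given by $s-1$ linear equations in $x$ and one more involving $u$. So Bézout's inequality gives $\deg\Psi\le\gamma\delta^{d+1}rL$.

Since $\Theta\not\equiv0$ on $b$, the polynomial $\Psi(x,0)$ is non-zero. On $b$ it equals $\Psi(x,0)-\Psi(x,\Theta)$, a multiple of $\Theta$. It therefore vanishes to order at least $T/2$ at each $x(\alpha)$. Its norm from $K$ to $\Q$ vanishes to that order at these points and at all their conjugates.

By (S), this finite set lies on a hypersurface of degree at most $\gamma\delta^{d+1}rL/T=\gamma\delta^{d+1}r\Lambda$. The set is Galois-stable, so the equation can be taken in $\Z[x]$.
\end{proof}

\subsection{Induction and conclusion}

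We prove the following assertion by induction on $w$.

\begin{quote}
\emph{Let $W$ be an irreducible cone of projective dimension $w$ and degree $m$, rational along $b$. The points $\alpha$ of the relations of $\mathcal R$ with $\tc\in W$ are zeros of a non-zero element of $\Z[x]$ of degree at most $\gamma(\delta\eta mX)^\kappa$, with $\eta$ omitted in case \textup{(c)}.}
\end{quote}

Suppose first that $W\subset\mathcal H$. Let $E\subset\mathcal H$ be its linear span, and let $\psi$ be a ratio of Plücker coordinates of $E\Phi(z)^{-1}$. For each $z$ in a dense open subset of $b$, the number $\psi(z)$ is algebraic over $\Q(z)$. That is, there is $\Psi\in\Z[z,u]$ with $\Psi(z,\cdot)\ne0$ and $\Psi(z,\psi(z))=0$ at that point. There are only countably many $\Psi$. By Baire's theorem one of them works on a non-meagre set, and so $\Psi(z,\psi(z))=0$ identically on $b$. Thus $\psi$ is an algebraic function and $E\subset E(b)$. The relations of $\mathcal R$ do not lift to $b$, so by Lemma \ref{lift} none of them has $\tc\in W$, and the constant polynomial $1$ will do.

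If $W\not\subset\mathcal H$ and $w=0$, then $W\cap\mathcal H=\{0\}$, and again there is no such relation.

Now let $W\not\subset\mathcal H$ and $w\ge1$. By Lemma \ref{wronsk} and (\ref{small}), the polynomial $g_0$ takes care of the relations with $\tc\in W\setminus Z$ and has degree within the required bound. Every other relation has $\tc$ in a non-zero irreducible component of $W\cap Z$. These components have dimension smaller than that of $W$, and they are rational along $b$ because $W$ and $Z$ are. Since $Z$ is defined by forms of degree $k$, Bézout's inequality bounds the sum of their degrees by $mk^w$. Apply the induction hypothesis to each component, and multiply $g_0$ by all the polynomials obtained. There are at most $n$ stages, so by (\ref{small}) the degree bound keeps the stated form.

Taking $W=\C^n$ gives Proposition \ref{key}, and completes the proof of Theorem \ref{main}. \hfill$\square$

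\begin{thebibliography}{99}\small

\bibitem{An} Y. André, \emph{$G$-functions and geometry}, Vieweg, 1989.

\bibitem{AB} Y. André, F. Baldassarri, Geometric theory of $G$-functions, in \emph{Arithmetic geometry (Cortona, 1994)}, Cambridge Univ. Press, 1997, 1--22.

\bibitem{BBU} G. Baldi, G. Binyamini, D. Urbanik, Algebraic Hodge generic points are dense, arXiv:2606.08882.

\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BB} D. Bertrand, F. Beukers, Équations différentielles linéaires et majorations de multiplicités, \emph{Ann. Sci. École Norm. Sup.} 18 (1985), 181--192.

\bibitem{Be} F. Beukers, A refined version of the Siegel--Shidlovskii theorem, \emph{Ann. of Math.} 163 (2006), 369--379.

\bibitem{Bi19} G. Binyamini, Zero counting and invariant sets of differential equations, \emph{Int. Math. Res. Not.} (2019), no.~13.

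\bibitem{Bi22} G. Binyamini, Point counting for foliations over number fields, \emph{Forum Math. Pi} 10 (2022), e6.

\bibitem{BNZ} G. Binyamini, D. Novikov, B. Zak, Wilkie's conjecture for Pfaffian structures, \emph{Ann. of Math.} 199 (2024), 795--821.

\bibitem{Bo70} E. Bombieri, Algebraic values of meromorphic maps, \emph{Invent. Math.} 10 (1970), 267--287.

\bibitem{Bo81} E. Bombieri, On $G$-functions, in \emph{Recent progress in analytic number theory}, vol.~2, Academic Press, 1981, 1--67.

\bibitem{Ch} M. Chardin, Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique, \emph{Bull. Soc. Math. France} 117 (1989), 305--318.

\bibitem{CY} G. Comte, Y. Yomdin, Zeroes and rational points of analytic functions, \emph{Ann. Inst. Fourier} 68 (2018), 2445--2476.

\bibitem{DZ} P. Dèbes, U. Zannier, Hilbert's irreducibility theorem and $G$-functions, \emph{Math. Ann.} 309 (1997), 491--503.

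\bibitem{DV} L. Di Vizio, On the arithmetic size of linear differential equations, \emph{J. Algebra} 242 (2001), 31--59.

\bibitem{Ga} C. Gasbarri, Horizontal sections of connections on curves and transcendence, \emph{Acta Arith.} 158 (2013), 99--128.

\bibitem{PW} J. Pila, A. J. Wilkie, The rational points of a definable set, \emph{Duke Math. J.} 133 (2006), 591--616.

\bibitem{Sh} A. B. Shidlovskii, \emph{Transcendental numbers}, de Gruyter, 1989.

\bibitem{Sk} H. Skoda, Estimations $L^2$ pour l'opérateur $\bar\partial$ et applications arithmétiques, in \emph{Lecture Notes in Math.} 578, Springer, 1977, 314--323.

\bibitem{Su} A. Surroca, Sur le nombre de points algébriques où une fonction analytique transcendante prend des valeurs algébriques, \emph{C. R. Math. Acad. Sci. Paris} 334 (2002), 721--725.

\bibitem{Wa77} M. Waldschmidt, Propriétés arithmétiques de fonctions de plusieurs variables (II), in \emph{Lecture Notes in Math.} 578, Springer, 1977, 108--135.

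\bibitem{Wa81} M. Waldschmidt, Transcendance et exponentielles en plusieurs variables, \emph{Invent. Math.} 63 (1981), 97--127.

\end{thebibliography}

\end{document}
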